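\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Conn}{Conn}
\DeclareMathOperator{\Higgs}{Higgs}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\hA}{\widehat{\mathcal A}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\sL}{\mathsf L}
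\newcommand{\sX}{\mathsf X}
\newcommand{\bT}{\mathbf T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bs}{\mathbf s}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[The categorical $q$-Langlands correspondence]{$(\GL(N),q)$-opers at roots of unity and the categorical $q$-Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a categorical $q$-Langlands correspondence for $\GL(N)$ when $q$ is a root of unity of odd order $\ell$. The observables of the XXZ model then form an Azumaya algebra on an open part of the moduli space of multiplicative Higgs bundles on the projective line. For generic singularities and chains of length greater than $\ell$, we show that its Brauer class extends to the whole moduli space, and that the resulting twisted derived category is equivalent to the derived category of the moduli space of $q$-connections. The equivalence takes points to Hecke eigensheaves and $q$-opers to the eigenvalue equations of the transfer matrices. For chains of any length at least two, we also identify the spectrum on a cyclic representation with the set of $q$-opers of prescribed $\ell$-curvature, multiplicities included.
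\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Opers and geometric Langlands in positive characteristic}

The geometric Langlands correspondence matches $D$-modules on the moduli of bundles on a curve with coherent sheaves on the moduli of flat bundles. Its most explicit part is due to Beilinson and Drinfeld \cite{BD}. The skyscraper sheaf at an oper corresponds to the system of eigenvalue equations for the quantum Hitchin Hamiltonians, which on the projective line are those of the Gaudin model. Behind the description of the Gaudin spectrum by opers there is thus an equivalence of categories.

In characteristic $p$, differential operators form an Azumaya algebra over the cotangent bundle, and a flat bundle has a spectral curve defined by its $p$-curvature. Bezrukavnikov and Braverman \cite{BB} used this to prove the equivalence for $\GL(N)$ over the locus of smooth spectral curves. Groechenig \cite{Gr} extended it to integral spectral curves, and Chen and Zhu \cite{CZ} treated other groups. Bezrukavnikov and Travkin \cite{BT} proved that for $\GL(N)$ it takes opers to the systems of Beilinson and Drinfeld. These works are the model for the present one.

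\subsection{$q$-connections and the categorical $q$-Langlands correspondence}

Koroteev, Sage, and Zeitlin \cite{KSZ} introduced $q$-opers in type $A$ and matched them with solutions of the XXZ Bethe equations; other groups were treated in \cite{FKSZ}. This $q$-Langlands correspondence is a bijection of sets. Elliott and Pestun \cite{EP} proposed a categorical version, with the quantized moduli space of multiplicative Higgs bundles on one side and the moduli space of $q$-connections on the other. Rains \cite{Ra} has constructed derived equivalences of this kind for two-dimensional moduli spaces. We know of no such result in higher dimension.

In this paper, we prove the categorical statement for every $N$ when $q$ has odd order $\ell\ge3$. Let $\cA$ be the algebra of observables of the $\mathfrak{gl}_N$ XXZ chain of length $n$, with the quantum determinant and the twists fixed and generic. It is an Azumaya algebra on a dense affine open subset $M$ of the space $\Higgs$ of multiplicative Higgs bundles. Our main result, Theorem~\ref{main}, states that for $n>\ell$ its Brauer class extends to a class $\alpha$ on $\Higgs$, and that there is an equivalence
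\[
\Phi:D^b(\Conn)\xrightarrow{\ \sim\ }D^b(\Higgs,\alpha),
\]
where $\Conn$ is the moduli space of $q$-connections. The equivalence holds over the entire Hitchin base. It sends each $q$-connection to a Hecke eigensheaf. It sends the structure sheaf of the space of $q$-opers to $\cA$, with functions on $q$-opers acting as transfer matrices. An individual $q$-oper therefore goes to the eigenvalue problem of the XXZ model. Since $D^b(\cA\text{-mod})$ is a quotient of $D^b(\Higgs,\alpha)$, the theorem also describes the whole derived category of $\cA$-modules in terms of difference equations.

Both sides are twisted forms of one family of compactified Jacobians, so Arinkin's autoduality \cite{Ar} provides a functor once the twists are matched. The difficulty is to match them and to locate the opers. Our method is a rigidity argument. The transfer matrices split $\cA$ by a Cohen--Macaulay sheaf of rank one. A computation of a Picard group shows that this sheaf is a power of the one defined by the universal $q$-oper. At a suitable conifold point only the powers $0$ and $\pm1$ are Cohen--Macaulay, and the power $0$ is excluded because $\cA$ is not split.

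The hypothesis $n>\ell$ is used only in Lemmas~\ref{pic} and \ref{cone}. We expect that it can be dropped, but we do not prove this. The case in which $q$ is not a root of unity remains open.

\subsection{Cyclic representations and the spectra of XXZ models}

At a root of unity a generic irreducible representation has no highest weight vector, so the usual algebraic Bethe ansatz does not apply. These cyclic representations underlie the chiral Potts model and its higher rank versions \cite{BS,BKMS}. Tarasov \cite{Ta} classified the generic ones. He attached to each a classical matrix polynomial $\sL(x)$ by averaging the monodromy matrix over the $\ell$th roots of unity.

We show that the joint eigenvalues of the transfer matrices on such a representation are exactly the $q$-opers whose $\ell$-curvature has the same spectral curve as $\sL(x)$ (Theorem~\ref{spectrum} and Corollary~\ref{allchains}). This needs no lower bound on $n$ in terms of $\ell$. It includes multiplicities and homogeneous chains. For $N=2$, completeness was studied by separation of variables; see \cite{GN}.

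The functional relation behind this result (Theorem~\ref{curv}) goes back to \cite{BS} for $N=2$. Higher rank versions appear in the work of Sergeev \cite{Se}, and it is closely related to the formula of Frenkel and Mukhin \cite{FM} for the characters of Frobenius pullbacks. We include a short proof. Iterates of a different $q$-connection, arising in quantum $K$-theory, are studied in \cite{KS}.

\subsection{Structure of the paper}

Section~\ref{s:opers} introduces $q$-opers, $q$-connections, and multiplicative Higgs bundles. In Section~\ref{s:xxz}, we relate the transfer matrices to the $\ell$-curvature and establish the Azumaya property. Section~\ref{s:spec} describes the spectrum. Finally, in Section~\ref{s:main}, we construct the equivalence and prove its properties.

\section{$(\GL(N),q)$-opers and their $\ell$-curvature}\label{s:opers}

\subsection{Definitions}

Fix $N,n\ge2$, an odd integer $\ell\ge3$, and a primitive $\ell$th root of unity $\ep$. Set
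\[
q=\ep^2,\qquad x=z^\ell,\qquad g=\sum_{k=1}^{N-1}(kn-1).
\]
For a polynomial $f(z)$ with commuting coefficients, put $\av f(x)=\prod_{j=0}^{\ell-1}f(q^jz)$.

Let $\D$ be the algebra generated by $z^{\pm1}$ and $\nabla^{\pm1}$ with $\nabla z=qz\nabla$. It is a domain, and it is an Azumaya algebra of degree $\ell$ over the torus with coordinates $x$ and $\lambda=\nabla^\ell$. For $P\in\D$, let $m(P)$ be the matrix of right multiplication by $P$ in the basis $1,\nabla,\dots,\nabla^{\ell-1}$ of $\D$ over $\C[z^{\pm1},\lambda^{\pm1}]$. The reduced norm is $\Nrd P=\det m(P)$.

A \emph{singularity datum} $\bs$ consists of twists $\kappa,\kappa'\in(\C^*)^N$ and a polynomial $\Lambda(z)$ of the form \eqref{shape} below with $k=N$. We write $z_1,\dots,z_{Nn}$ for the roots of $\Lambda$ and $e_k$ for the elementary symmetric functions.

\begin{Def}
A \emph{$(\GL(N),q)$-oper of type $\bs$} is an operator
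\[
P=\nabla^N-T_1(z)\nabla^{N-1}+\dots+(-1)^NT_N(z),\qquad T_N=\Lambda,
\]
whose coefficients are polynomials of the form
\begin{equation}\label{shape}
T_k(z)=e_k(\kappa)+\dots+q^{-nk(k-1)/2}e_k(\kappa')z^{kn}.
\end{equation}
\end{Def}

This is the scalar form of a $(\GL(N),q)$-oper in the sense of \cite{KSZ}. These operators form an affine space $\Op$ of dimension $g$. The \emph{Hitchin base} $B$ is the $g$-dimensional affine space of polynomials
\[
\lambda^N-H_1(x)\lambda^{N-1}+\dots+(-1)^N\av\Lambda(x),\qquad
H_k(x)=e_k(\kappa^\ell)+\dots+e_k(\kappa'^\ell)x^{kn}.
\]

\begin{Lem}\label{finite}
The reduced norm defines a finite flat map $\psi:\Op\to B$ of degree $\ell^g$. The same is true in the family over all singularity data.
\end{Lem}

\begin{proof}
Since $\D$ is a domain, $\Nrd$ commutes with taking leading forms for any grading of $z$ and $\nabla$. Thus $\Nrd P$ has the same Newton triangle as $P$, and its edge polynomials are the norms of those of $P$. For $P\nabla^{-N}$ the edge polynomials are $\prod(1-\kappa_i\nabla^{-1})$, $\prod(1-\kappa_i'z^n\nabla^{-1})$, and $(-1)^N\Lambda\nabla^{-N}$. It follows that $\Nrd P\in B$.

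The map $\psi$ is given by $g$ polynomials of degree at most $\ell$ in $g$ variables. Their homogeneous parts of degree $\ell$ compute the norm of an operator supported in the interior of the triangle, so they have no common zero other than the origin. This proves the lemma.
\end{proof}

\subsection{Spectral curves and multiplicative Higgs bundles}

A point $b\in B$ defines a curve $C_b$ of arithmetic genus $g$ in the total space of $\cO(n)$ over the projective line with coordinate $x$. Its points with $x=0$, $x=\infty$, or $\lambda=0$ do not depend on $b$, and we call them \emph{boundary points}. Let $O_i$ and $O_i'$ be the points over $0$ and $\infty$ that correspond to $\kappa_i^\ell$ and $\kappa_i'^\ell$.

We say that $\bs$ is \emph{nondegenerate} if each of the lists $(z_m^\ell)$, $(\kappa_i^\ell)$, $(\kappa_i'^\ell)$ has distinct entries and every $C_b$ is integral. This holds for generic $\bs$. Indeed, a proper component of $C_b$ gives a multiplicative relation among proper sublists, obtained by comparing the constant and leading terms of its restriction to $\lambda=0$.

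For the rest of this section, $\bs$ is nondegenerate. The curves are then smooth at the boundary. Let $\cC\to B$ be the universal curve. The complement $\cC^\circ$ of the boundary is a trivial $\mathbb A^{g-1}$-bundle over the $(x,\lambda)$-torus. Hence $\cC$ is smooth, and so is the general $C_b$.

A \emph{multiplicative Higgs bundle} of type $\bs$ is a vector bundle $E$ of rank $N$ on $\PP^1$ with a map $E\to E(n)$ whose characteristic polynomial lies in $B$. Equivalently, it is a torsion-free sheaf $\cF$ of rank one on some $C_b$. Let $h:\Higgs\to B$ be the moduli space of those with $\deg E=0$. After twisting by a multiple of $O_1$, this is the relative compactified Jacobian of $\cC$. It is flat and projective over $B$ with integral fibers, and it contains the Jacobian $J$ as a fiberwise dense open set.

Let $\sX$ be the variety of matrix polynomials $\sL(x)$ of degree $n$ whose constant term is invertible and upper triangular and whose leading coefficient is invertible and lower triangular. Its dimension is $d=N^2n+N$. Let $\sX_\bs\subset\sX$ be the locus where $\det\sL=\av\Lambda$ and these two coefficients have diagonals $\kappa^\ell$ and $\kappa'^\ell$. The diagonal torus $H\subset\mathrm{PGL}(N)$ acts on $\sX_\bs$ by conjugation, and the action is free because the spectral curves are integral. Set $M=\sX_\bs/H$.

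For $0\le i<N$, put $D_i=O_1'+\dots+O_i'+O_{i+1}+\dots+O_N$, and let $\Theta_i\subset\Higgs$ be the theta divisor defined by $H^0(\cF(-D_i))\neq0$.

\begin{Lem}\label{theta}\leavevmode
\begin{enumerate}
\item $M$ is the complement of $\bigcup\Theta_i$ in $\Higgs$.
\item Every point of $\Higgs$ can be moved into $M$ by tensoring with a line bundle of degree zero.
\item For every $b$ and $i$, there is a point of $\Theta_i$ over $b$ which lies on no other $\Theta_j$ and at which $\Theta_i\to B$ is smooth.
\end{enumerate}
\end{Lem}

\begin{proof}
The first part is a variant of Beauville's theorem \cite{Be}. The condition $\cF\notin\Theta_0$ says that $E$ is trivial. The remaining conditions then say that the flags of eigenspaces at $0$ and $\infty$, taken in opposite orders, are in general position. A basis adapted to both flags is unique up to scaling.

For (2) and (3), recall that twisting a torsion-free sheaf by a general smooth point lowers $h^1$ by one if $h^1>0$. To prove (2) for a single $\Theta_i$, subtract smooth points until $h^0=0$ and then add the same number of general points. Since $J_b$ is irreducible, a general twist works for all $i$.

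For (3), we first note that $D_i$ and $D_j$ are not linearly equivalent when $i\ne j$. The direct image of $\cO_{C_b}$ is $\bigoplus_k\cO(-kn)$ and $n\ge2$, so every function with at most simple poles over $\infty$ and no other poles is linear in $x$. If nonconstant, it has $N$ poles, while $|i-j|<N$.

Now take $\cF(-D_i)=\cO(\Gamma)$, where $\Gamma$ is a sum of $g-1$ general smooth points. Then $h^0(\cF(-D_i))=1$, and $h^0(\cF(-D_j))=0$ for $j\neq i$. The differential along $J_b$ of the equation of $\Theta_i$ is the product of a nonzero section of $\cO(\Gamma)$ and a nonzero section of $\omega_{C_b}(-\Gamma)$. This product is nonzero because $C_b$ is integral.
\end{proof}

\subsection{$q$-connections}

\begin{Def}
A \emph{$q$-connection of type $\bs$} is a vector bundle $E$ of rank $N$ and degree $nN(N-1)/2$ on the projective line with coordinate $z$, together with a map $\nabla:E\to E(n\cdot\infty)$ satisfying $\nabla(fs)=f(qz)\nabla s$. We require that $\det\nabla$ be a nonzero multiple of $\Lambda$, that $\nabla$ have eigenvalues $\kappa_i$ on $E_0$, and that $z^{-n}\nabla$ have eigenvalues $\kappa_i'$ on $E_\infty$.
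\end{Def}

Let $\Conn$ be the moduli space of $q$-connections. The \emph{$\ell$-curvature} $\nabla^\ell$ is $\cO$-linear and commutes with $\nabla$, so its characteristic polynomial lies in $B$. This gives a map $\Conn\to B$. Let $\pi:\widetilde\cC\to\cC$ be the cyclic cover $x=z^\ell$. A $q$-connection over $b$ is the direct image of a torsion-free sheaf $\cL$ of rank one on $\widetilde C_b$, its \emph{spectral sheaf}.

A $q$-oper $P$ defines a $q$-connection with basis $1,\nabla,\dots,\nabla^{N-1}$ over the affine line, subject to the relation $P=0$. We extend it to $\infty$ using the basis $z^{n(N-1-k)}\nabla^k$. Formula \eqref{shape} gives the required eigenvalues. Away from the boundary its spectral sheaf is $\D/\D P$, the cokernel of $m(P)$. We therefore obtain a map $\sigma:\Op\to\Conn$ whose composition with the map to $B$ is $\psi$.

\begin{Prop}\label{torsor}
\'Etale locally on $B$, there is a $q$-connection whose spectral sheaf $\tau$ is invertible. For any such $\tau$, the map $\cF\mapsto\pi^*\cF\otimes\tau$ identifies the compactified Jacobian with $\Conn$.
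\end{Prop}

\begin{proof}
For $U$ \'etale over $\cC$, let $\cG(U)$ be the groupoid of line bundles on $\pi^{-1}U$ with a semilinear operator $\nabla$ such that $\nabla^\ell=\lambda$. As in the definition, $\nabla$ has a pole of order $n$ over $\infty$, takes the values $\kappa_i$ and $\kappa_i'$ over $O_i$ and $O_i'$, and vanishes only at the points $(z_m,0)$.

Such objects exist locally. Away from $\lambda=0$, compose the shift $z\mapsto qz$ with a suitable branch of $\lambda^{1/\ell}$. Near $(z_m^\ell,0)$ the cover $\pi$ splits, and we use $\lambda$ on the sheet through $z_m$ and $1$ on the other sheets.

Let $\tau\in\cG(U)$, and let $\cL$ be a torsion-free sheaf with an operator of the same kind. Since $\lambda$ is a local coordinate at $(z_m,0)$, both operators have a simple zero there. They therefore induce an action of $\Z/\ell$ on $\cL\otimes\tau^{-1}$. This action is trivial on the fibers at the fixed points, so $\cL\otimes\tau^{-1}$ descends to $U$. Thus $\cG$ is a $\mathbb G_m$-gerbe, and $q$-connections are $\cG$-twisted torsion-free sheaves of rank one.

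Since $\cC$ is smooth, the class of $\cG$ comes from $H^2(\cC,\mu_r)$ for some $r$. By proper base change, over a strict henselization of $B$ this group is generated by the class of $\cO(O_1)$. Hence $\cG$ has a section $\tau$ \'etale locally on $B$. Each fiber carries a $q$-oper, so twisting $\tau$ by a multiple of $\pi^*O_1$ gives it the prescribed degree.
\end{proof}

Over $\cC^\circ$, the $\cG$-twisted sheaves are just $\D$-modules.

\section{The XXZ model at a root of unity}\label{s:xxz}

\subsection{Monodromy matrices and the Frobenius center}

Consider the trigonometric $R$-matrix
\begin{multline*}
R(u,v)=(u-v)\sum_{i\ne j}E_{ii}\otimes E_{jj}+(\ep^{-1}u-\ep v)\sum_iE_{ii}\otimes E_{ii}\\
+(\ep^{-1}-\ep)\Big(u\sum_{i>j}E_{ij}\otimes E_{ji}+v\sum_{i<j}E_{ij}\otimes E_{ji}\Big)
\end{multline*}
and the algebra generated by the coefficients of a matrix $L(z)$ of degree $n$ with relations
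\begin{equation}\label{RLL}
R(u,v)L_1(u)L_2(v)=L_2(v)L_1(u)R(u,v).
\end{equation}
We take the constant term of $L$ to be upper triangular and its leading coefficient to be lower triangular, and we invert their diagonal entries $K_i$ and $K_i'$. For $n=1$ this is the extended quantum group $U=U^{\mathrm{ext}}_\ep(\mathfrak{gl}_N)$ of \cite{GM}. In general, let $\hA$ be its image in $U^{\otimes n}$ under $L\mapsto L^{[1]}\cdots L^{[n]}$. The proof of Lemma~\ref{free} will show that this map is injective.

The algebra $\hA$ is graded by the root lattice, and $K_iL_{jk}=\ep^{\delta_{ik}-\delta_{ij}}L_{jk}K_i$. The elements $c_i=K_iK_i'$ are central. The coefficients of any one entry $L_{ij}(z)$ commute. The \emph{transfer matrices} are
\[
\bT_k(z)=\sum_{a_1<\dots<a_k}\ \sum_{w\in S_k}(-\ep)^{-\mathrm{inv}(w)}
L_{a_{w(1)}a_1}(z)\cdots L_{a_{w(k)}a_k}(q^{1-k}z).
\]
Their coefficients commute, and the quantum determinant $\bT_N$ is central (see, for example, \cite{CFRS}). They have the form \eqref{shape} with $K,K'$ in place of $\kappa,\kappa'$. All of this remains true when $\ep$ is replaced by an indeterminate $t$.

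We use the following facts from \cite{DK,DKP}. The algebras $U^{\otimes n}$ are domains. The $\ell$th powers of the generators of $U$ are central and algebraically independent. The maximal dimension of an irreducible $U$-module is $\ell^{N(N-1)/2}$. Finally, varying $t$ gives a Poisson bracket on the $\ell$th powers, which is a nonzero multiple of the standard bracket on the dual group. In matrix form, this is the case $n=1$ of the Sklyanin bracket \eqref{skl} below.

Let $S$ be the algebra generated by $y_1,\dots,y_N$ with $y_jy_i=\ep y_iy_j$ for $i<j$, and put $Y_i(z)=\sum_jL_{ij}(z)y_j$. Contracting \eqref{RLL} with the products $y_ay_b$ gives
\[
Y_i(u)Y_i(v)=Y_i(v)Y_i(u),\qquad Y_j(z)Y_i(q^{-1}z)=\ep Y_i(z)Y_j(q^{-1}z)\quad(i<j).
\]
The second relation says that $L(z)\nabla^{-1}$ is a right-quantum, or $\ep$-Manin, matrix. Equivalently, $y_i\mapsto Y_i(z)\nabla^{-1}$ defines a homomorphism $\delta:S\to\hA\otimes\D\otimes S$.

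Let $\sL(x)$ be the matrix with entries $\av{L_{ij}}(x)$. The centrality and multiplicativity of $\sL$ are due to Tarasov \cite{Ta}.

\begin{Lem}\label{frob}
We have $\sL=\sL^{[1]}\cdots\sL^{[n]}$ and $\delta(y_i^\ell)=\lambda^{-1}\sum_j\sL_{ij}(x)y_j^\ell$. The coefficients of $\sL$ generate a central subalgebra $Z_0\cong\cO(\sX)$, once we adjoin the $K_i^{-\ell}$ and $K_i'^{-\ell}$.
\end{Lem}

\begin{proof}
For $n=1$, write $Y_i=a+zb$. The elements $a$ and $b$ commute, so $\delta(y_i^\ell)=(a^\ell+xb^\ell)\lambda^{-1}$. The summands of $a$ commute pairwise up to the factor $q$, as do those of $b$. The $q$-binomial theorem now gives the formula for $\delta(y_i^\ell)$.

On each graded piece of $S$, the matrix of $\delta$, with the power of $\nabla$ removed, is multiplicative in $L$. The formula therefore holds for all $n$ with $\sL^{[1]}\cdots\sL^{[n]}$ in place of $\sL$. On the other hand, the coefficient of $y_j^\ell$ in $\prod_sY_i(q^{-s}z)$ is $\av{L_{ij}}$. This proves the two identities, and hence centrality. Algebraic independence follows because the multiplication of linear factors has surjective differential at a generic tuple of diagonal matrices.
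\end{proof}

\subsection{Transfer matrices and the $\ell$-curvature}

Put $\bP=\sum_{k=0}^N(-1)^k\bT_k(z)\nabla^{N-k}$, where $\bT_0=1$. This is a $q$-oper with coefficients in a commutative subalgebra of $\hA$.

\begin{Thm}\label{curv}
We have $\Nrd\bP=\det(\lambda-\sL(x))$.
\end{Thm}

\begin{proof}
The quantum MacMahon theorem \cite{GLZ} states that $\bP\nabla^{-N}$ is inverse to the formal series $\sum_m\tr(\delta|S_m)$, where $S_m$ is the degree $m$ part of $S$. Filter $S$ by the powers of the ideal $I$ generated by the central elements $y_i^\ell$. By Lemma~\ref{frob}, $\delta$ preserves this filtration. The associated graded algebra is $\C[y_1^\ell,\dots,y_N^\ell]\otimes S/I$, and the trace on the first factor is $\det(1-\lambda^{-1}\sL)^{-1}$. Hence
\[
\bP\nabla^{-N}\cdot G=\det(1-\lambda^{-1}\sL(x)),\qquad G=\tr(\delta|S/I).
\]
As $S/I$ is finite-dimensional, $G$ is a polynomial in $z$ and $\nabla^{-1}$. By the last equation, its coefficients lie in the commutative domain generated by $Z_0$ and the transfer matrices.

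Taking reduced norms, we see that $\Nrd(\bP\nabla^{-N})$ divides $\det(1-\lambda^{-1}\sL)^\ell$. The polynomial $\det(\lambda-\sL)$ is absolutely irreducible, since it is monic in $\lambda$ and has irreducible specializations by Lemma~\ref{theta}. Both $\Nrd(\bP\nabla^{-N})$ and $\det(1-\lambda^{-1}\sL)$ have constant term $1$ and degree $N$ in $\lambda^{-1}$, so they are equal.
\end{proof}

\subsection{The Azumaya property}

Let $\hA^H$ be the part of $\hA$ of weight zero. The \emph{algebra of observables} of type $\bs$ is
\[
\cA=\hA^H\big/\big(\bT_N-\Lambda,\ K_i-\kappa_i,\ K_i'-\kappa_i'\big).
\]
It is an algebra over $\cO(M)$, and it acts on the weight spaces of the spin chain with quantum determinant $\Lambda$ and twists $\kappa,\kappa'$. The transfer matrices define a homomorphism $\cO(\Op)\to\cA$. By Theorem~\ref{curv}, its restriction to $\cO(B)$ is $h^*$.

\begin{Thm}\label{azumaya}
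The following hold for all $\bs$ in a dense open set of nondegenerate data.
\begin{enumerate}
\item $M$ is a smooth symplectic variety of dimension $2g$, and $\Higgs$ is smooth.
\item $\cA$ is an Azumaya algebra of degree $\ell^g$ on $M$.
\item The Hamiltonian vector fields of the coordinates on $B$ commute. They lift to commuting derivations of $\cA$ which annihilate $\cO(\Op)$.
\item The Brauer class of $\cA$ is nonzero.
\end{enumerate}
\end{Thm}

From now on, we call such $\bs$ \emph{generic}. The proof requires two lemmas. Let $Z_1$ be the central subalgebra of $\hA$ generated by $Z_0$, the $c_i$, and the coefficients of $\bT_N$. The first lemma is a form of Tarasov's classification \cite{Ta}.

\begin{Lem}\label{free}
The algebra $\hA$ is a free $Z_0$-module of rank $\ell^d$. The extension $Z_1/Z_0$ has degree $\ell^{Nn+N}$, and $\hA$ is generically Azumaya of degree $\ell^{nN(N-1)/2}$ over $Z_1$.
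\end{Lem}

\begin{proof}
After division by $u-v$, the relations \eqref{RLL} allow one to sort any monomial first by rows and then by columns (cf.\ \cite{GM}). The commutative algebra generated by the coefficients of $L_{ij}$ is spanned over the coefficients of $\av{L_{ij}}$ by $\ell^r$ elements, where $r$ is the number of coefficients. Therefore $\hA$ is spanned over $Z_0$ by $\ell^d$ elements.

Next, we construct an irreducible module of dimension $\ell^{nN(N-1)/2}$. Take $n$ irreducible $U$-modules of maximal dimension, and let $L^{[k]}(z)$ act by $A_k+s^kzB_k$ for a small number $s$. As $s\to0$, suitable multiples of $L(s^{-m-1/2})$ tend to
\[
G_m=B_1\cdots B_mA_{m+1}\cdots A_n,\qquad 0\le m\le n.
\]
It suffices to show that the entries of the $G_m$ generate the full matrix algebra. The algebra they generate contains the entries of $G_1G_0^{-1}=B_1A_1^{-1}$, and hence those of its Gauss factors. On the first module $K_iK_i'$ and $K_i^\ell$ are scalars and $\ell$ is odd, so we recover all entries of $A_1$ and $B_1$. We may now cancel the first factor and continue by induction.

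Finally, consider tensor products of irreducible highest weight modules. On the highest weight vector, the $L_{ii}(z)$ act by arbitrary polynomials $d_i(z)$ of degree $n$ with $d_i(0)\ne0$. The matrix $\sL$ acts by $\mathrm{diag}(\av{d_i})$, and $\bT_N$ acts by a product of shifts of the $d_i$. Fix such an $\sL$ whose determinant has simple roots. There are $\ell^{N(n+1)}$ choices of the $d_i$, and they give distinct values of $(\bT_N,c)$. Since $Z_0$ is normal, $Z_1/Z_0$ has degree at least $\ell^{Nn+N}$.

The rank of the domain $\hA$ over $Z_0$ is thus at least $\ell^{Nn+N}\ell^{nN(N-1)}=\ell^d$. All the bounds are therefore equalities, and the ordered monomials form a basis.
\end{proof}

We now recall the Sklyanin bracket on $\sX$. Write a Laurent polynomial matrix as $\varphi=\varphi_++\varphi_-$. Here $\varphi_+$ is polynomial in $x$ with upper triangular constant term, $\varphi_-$ is polynomial in $x^{-1}$ with lower triangular constant term, and the two constant terms have the same diagonal. View $\varphi$ as the covector $\dot\sL\mapsto\Res_0\tr(\varphi\dot\sL)\,dx/x$. The bracket sends it to the vector
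\begin{equation}\label{skl}
(\sL\varphi)_+\sL-\sL(\varphi\sL)_+=-(\sL\varphi)_-\sL+\sL(\varphi\sL)_-.
\end{equation}
Multiplication of matrices is a Poisson map. By Lemma~\ref{frob}, the bracket on $Z_0$ obtained by varying $t$ is therefore a nonzero multiple of this one for all $n$. Its leaves are well understood (cf.\ \cite{HM}), and we need only the following case.

\begin{Lem}\label{leaves}
If the roots $x_m$ of $\det\sL$ are simple, then the covectors $dx_m$ and $d(c_i^\ell)$ form a basis of the kernel of the bracket at $\sL$.
\end{Lem}

\begin{proof}
The functions $\det\sL=\av{\bT_N}$ and $c_i^\ell$ are Casimirs, because they lift to central elements for all $t$. Suppose that \eqref{skl} vanishes, and put $X_\pm=(\sL\varphi)_\pm$. The value of the covector is
\[
\Res_0\tr\big(\dot\sL\sL^{-1}(X_++X_-)\big)\frac{dx}x.
\]
Compute the term with $X_+$ at $0$, and the term with $X_-$ at the other poles. By triangularity, the contributions of $0$ and $\infty$ add up to a combination of the $d\log c_i^\ell$. The equation $X_-\sL=\sL(\varphi\sL)_-$ shows that $X_-(x_m)$ preserves the image of $\sL(x_m)$, which is a hyperplane. Hence the residue at $x_m$ is a multiple of $dx_m$.

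The kernel is thus spanned by the given $Nn+N$ covectors. They are independent at a generic point, as one sees on diagonal matrices. Since the dimension of the kernel is upper semicontinuous, they are always independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{azumaya}]
By Lemma~\ref{free}, the ordered monomials remain independent at $t=\ep$, so the algebra defined over $\C[t^{\pm1}]$ is a flat deformation of $\hA$. If $\tilde f$ lifts $f\in Z_0$, then $(t-\ep)^{-1}[\tilde f,\,\cdot\,]$ induces a derivation of $\hA$. It kills $\bT_N$ and the $c_i$, and it acts on $Z_0$ as the Hamiltonian vector field of $f$.

Restrict to the locus where $\det\sL$ has simple roots. There the possible values of $(\bT_N,c)$ are the solutions of $\av{\bT_N}=\det\sL$ with the given $c_i^\ell$ and with the relation between $\prod c_i$ and the extreme coefficients of $\bT_N$. They form an \'etale cover of $\sX$ of degree $\ell^{Nn+N}$, which must be $\Spec Z_1$. By Lemma~\ref{leaves}, the symplectic leaves of $\Spec Z_1$ are the components of the fibers of $(\bT_N,c)$.

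The locus where $\hA$ is not Azumaya is stable under the above derivations, so it is a union of leaves (cf.\ \cite{BG}). It is a proper closed subset of an irreducible variety, and hence it misses the general fiber. So, for generic $\bs$, the restriction $\cA'$ of $\hA$ to $\sX_\bs$ is Azumaya of degree $\ell^{g+N-1}$.

The functions $K_i^\ell$ give a moment map for the action of $H$, so $M$ is the symplectic reduction of a fiber of $(\bT_N,c)$ by a free action. Thus $M$ is smooth and symplectic of dimension $2g$. By Lemma~\ref{theta}(2), translates of $M$ by local sections of $J$ cover $\Higgs$. This proves (1).

Let $e\in\cA'$ be the idempotent on which $K_i=\kappa_i$. The product $\prod K_i=\bT_N(0)$ is fixed, so there are $\ell^{N-1}$ possible joint eigenvalues of the $K_i$. The eigenspaces have equal dimensions. Indeed, if all $\sL_{ij}$ are nonzero then the invertible operators $L_{ij}(z)$, for general $z$, permute them transitively, and the general case follows by continuity.

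It follows that $e\cA'e$ is Azumaya of degree $\ell^g$. Its weights are divisible by $\ell$, so it is an $H$-equivariant algebra on the torsor $\sX_\bs\to M$. It descends to its part of weight zero, which is $\cA$. This proves (2).

By Theorem~\ref{curv}, a coefficient of $\det(\lambda-\sL)$ is a polynomial in the coefficients of the $\bT_k$. Use the same polynomial to lift it. These lifts commute with one another, with the $\bT_k$, and with the $K_i$ for all $t$. The corresponding derivations descend to $\cA$, which proves (3).

For (4), it is enough to map $\cA$ to a domain. For if $\cA$ were split, every nonzero quotient of it would have zero divisors. The realization of Verma modules by difference operators \cite{DJMM,ANO} gives, for any highest weight, a graded homomorphism from $U$ to a quantum torus. It sends the $K_i$ to multiples of monomials which implement the grading, and it sends central elements to their values on the highest weight vector.

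Take the tensor product of $n$ such homomorphisms, with highest weights chosen so that $\bT_N\mapsto\Lambda$ and $c_i\mapsto\kappa_i\kappa_i'$. In the lattice of monomials of weight zero, the monomials $K_i/K_{i+1}$ are independent, and they lie in the radical of the integral commutation form. So does the saturation of their span. Extend the values $K_i=\kappa_i$ to a character of this saturation. The corresponding quotient of the weight zero subalgebra is again a quantum torus, and $\cA$ maps to it.
\end{proof}

\section{$q$-opers and the spectrum of the XXZ model}\label{s:spec}

Let $\bs$ be generic. For each $\sL\in M$, the algebra $\cA$ has a unique irreducible module $V_\sL$ with central character $\sL$, and its dimension is $\ell^g$. A joint eigenvalue of the transfer matrices on $V_\sL$ is a point of $\Op$.

\begin{Thm}\label{spectrum}
Let $b=h(\sL)$. The joint eigenvalues of the transfer matrices on $V_\sL$ are exactly the $q$-opers in $\psi^{-1}(b)$. The multiplicity of each is the length of $\psi^{-1}(b)$ at that point.

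If the spectral sheaf of $\sL$ is invertible, and in particular if $C_b$ is smooth, then $V_\sL$ is free of rank one over $\cO(\psi^{-1}(b))$. In this case every joint eigenspace is a line.
\end{Thm}

\begin{proof}
Put $X=M\times_B\Op$. It is flat over $\Op$ with integral fibers, so it is integral. It is also finite and flat of degree $\ell^g$ over $M$. By Theorem~\ref{curv}, we have a homomorphism $\cO(X)\to\cA$. At the generic point of $M$, it embeds the field $\C(X)$ as a maximal subfield of a central simple algebra of degree $\ell^g$.

\'Etale locally on $M$, write $\cA=\End W$. Then $W$ is an $\cO_X$-module of generic rank one which is locally free over $M$. Any function on $\Op$ has the same characteristic polynomial on $W$ and on $\cO_X$, since this is so generically. Specializing at $\sL$ gives the first two statements.

The module $W$ is maximal Cohen--Macaulay on $X$. If the spectral sheaf is invertible, then $h$ is smooth at $\sL$, so $X$ is smooth above $\sL$ and $W$ is invertible there. Finally, $\psi^{-1}(b)$ is a complete intersection, so each of its local rings has a one-dimensional socle.
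\end{proof}

The genericity assumption can be removed from the first part of the theorem.

\begin{Cor}\label{allchains}
Let $V$ be any tensor product of $n$ irreducible $U$-modules of maximal dimension, and let $\sL$ be its averaged monodromy matrix. Fix a joint eigenspace of the $K_i$ in $V$, and let $\bs$ be the resulting singularity datum. The spectrum of the transfer matrices on this eigenspace consists, with multiplicities, of the $q$-opers $P$ of type $\bs$ with $\Nrd P=\det(\lambda-\sL(x))$.
\end{Cor}

\begin{proof}
These modules $V$ are parametrized by the $n$th power of the Azumaya locus of $U$, which is irreducible and dominates $\Spec Z_1$. The choice of an eigenspace gives an \'etale cover of this variety. On a dense open set, Theorem~\ref{spectrum} applies. The characteristic polynomials on both sides vary algebraically by Lemma~\ref{finite}, so they agree everywhere.
\end{proof}

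\section{The categorical $q$-Langlands correspondence}\label{s:main}

\subsection{The main theorem}

For a $\mathbb G_m$-gerbe $\alpha$ on $\Higgs$, let $D^b(\Higgs,\alpha)$ be the bounded derived category of $\alpha$-twisted coherent sheaves. If $\alpha|_M$ has the Brauer class of $\cA$, then twisted sheaves on $M$ can be identified with $\cA$-modules, uniquely up to tensoring with a line bundle. For standard facts on Brauer groups we refer to \cite{CS}.

Let $\cC^{\mathrm{sm}}$ be the smooth locus of $\cC\to B$. The \emph{Hecke maps}
\[
a_\pm:\cC^{\mathrm{sm}}\times_B\Higgs\longrightarrow\Higgs,\qquad (p,\cF)\longmapsto\cF(\pm(p-O_1)),
\]
modify a Higgs bundle along an eigenline. Recall that $q$-connections are sheaves on the spectral curves twisted by the gerbe $\cG$ of Proposition~\ref{torsor}.

\begin{Thm}\label{main}
Suppose that $n>\ell$ and that $\bs$ is generic. The Brauer class of $\cA$ extends uniquely to a class $\alpha$ on $\Higgs$, and there is an $\cO_B$-linear equivalence
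\[
\Phi:D^b(\Conn)\xrightarrow{\ \sim\ }D^b(\Higgs,\alpha)
\]
with the following properties.
\begin{enumerate}
\item For a suitable identification of twisted sheaves on $M$ with $\cA$-modules, we have $\Phi(\sigma_*\cO_{\Op})|_M\cong\cA$, and $\cO(\Op)$ acts by right multiplication by transfer matrices. For every $q$-oper $P$ with coefficients $T_k$,
\[
\Phi(\cO_{\sigma(P)})|_M\cong\cA\Big/\sum_k\cA\,\big(\bT_k(z)-T_k(z)\big),
\]
where the left ideal is generated by the coefficients in $z$.
\item For one of the two Hecke maps $a=a_\pm$, there is an equivalence of gerbes $a^*\alpha\cong\cG\boxtimes\alpha$. Under it, for every $q$-connection $E$ over $b\in B$, we have
\[
a^*\Phi(\cO_E)\cong E\boxtimes\Phi(\cO_E)\quad\text{on }C_b^{\mathrm{sm}}\times\Higgs_b.
\]
\end{enumerate}
\end{Thm}

We first construct the functor, and then prove four lemmas which identify its target.

\subsection{The twisted Fourier--Mukai transform}\label{s:fm}

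We use Arinkin's results \cite[Theorems A and C, Lemma 2.1]{Ar}, which hold for families of integral curves with planar singularities. There is a Poincar\'e sheaf $\cP$ on $\Higgs\times_B\Higgs$ such that $\cP$ and $\cP^\vee$ are flat over both factors, have Cohen--Macaulay fibers, and are kernels of autoequivalences. Where one argument is invertible, $\cP$ is a line bundle. It is symmetric, and
\begin{equation}\label{poinc}
\cP\Big(\cF,\cO\big(\textstyle\sum a_jp_j\big)\Big)=\bigotimes_j\cF_{p_j}^{\otimes a_j}
\end{equation}
for smooth points $p_j$. The sheaf $\cP$ is the direct image of this line bundle. In particular, a local section $\xi$ of $J$ defines a line bundle $\cP_\xi$ on $\Higgs$, multiplicative in $\xi$, and
\begin{equation}\label{equiv}
\cP(\cF\otimes\xi,\,\cdot\,)\cong\cP(\cF,\,\cdot\,)\otimes\cP_\xi.
\end{equation}

Choose $\tau_i$ as in Proposition~\ref{torsor} over an \'etale cover $(U_i)$ of $B$. Write $\tau_i=\pi^*\xi_{ij}\otimes\tau_j$, with all bundles rigidified over $O_1$. The $\xi_{ij}$ are transition bundles for the gerbe $\cG$. The line bundles $\cP_{\xi_{ij}}$ likewise define a gerbe $\gamma$ on $\Higgs$.

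Over $U_i$ we have $\Conn\cong\Higgs$, and by \eqref{equiv} the copies of $\cP$ glue to a $\gamma$-twisted sheaf $\cK$ on $\Conn\times_B\Higgs$. Whether a kernel is invertible can be checked \'etale locally on $B$. Hence $\cK$ and $\cK^\vee$ define equivalences
\begin{equation}\label{FM}
\Phi_\pm:D^b(\Conn)\xrightarrow{\ \sim\ }D^b(\Higgs,\pm\gamma).
\end{equation}
This way of twisting Arinkin's transform is well known; see \cite{Gr,HS}.

\subsection{The splitting defined by the transfer matrices}

Put $F=\C(B)$ and $F'=\C(\Op)$, and let $C$ be the generic spectral curve, a smooth curve over $F$. Let $\alpha\in\Br(M)$ be the class of $\cA$. As before, let $X=M\times_B\Op$.

View $\cA$ as a left module over itself, with $\cO(X)$ acting on the right. It defines an $\alpha$-twisted sheaf $\cV$ on $X$, locally equal to the dual of the module $W$ in the proof of Theorem~\ref{spectrum}. Thus $\cV$ has generic rank one, and its direct image to $M$ is locally free. In particular, $\cV$ is maximal Cohen--Macaulay and $\alpha$ is split by the extension $F'/F$.

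\begin{Lem}\label{extend}
The class $\alpha$ extends uniquely to $\Higgs$.
\end{Lem}

\begin{proof}
By purity, it suffices to show that the residue $\partial_i\in H^1(F(\Theta_i),\Q/\Z)$ of $\alpha$ along $\Theta_i$ vanishes. Since $F'$ splits $\alpha$, this residue dies over $F'(\Theta_i)$. The generic fiber of $\Theta_i$ is a translate of the theta divisor of a smooth curve, so it is geometrically integral. Therefore $\partial_i$ is the pullback of a character $\rho_i\in H^1(F,\Q/\Z)$.

Let $\Delta\subset B$ be a prime divisor. By Lemma~\ref{theta}(3), there is a prime divisor $\Delta'\subset\Theta_i$ dominating $\Delta$ which is contained in no other $\Theta_j$ and along which $\Theta_i\to B$ is generically smooth. The second residues of a Brauer class at a point of codimension two sum to zero \cite{Ka}. At $\Delta'$, only $\Theta_i$ contributes. So $\partial_i$ is unramified at $\Delta'$, and $\rho_i$ is unramified at $\Delta$. As $B$ is an affine space, $\rho_i=0$.
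\end{proof}

Extend $\cV$ from $M_{F'}$ to an $\alpha$-twisted line bundle $\overline\cV$ on $J_{F'}$. For $F$-embeddings $\chi,\chi':F'\to\bar F$, put
\[
u_{\chi\chi'}=\overline\cV_\chi\otimes\overline\cV_{\chi'}^{-1}\in\Pic(J_{\bar F}).
\]

\begin{Lem}\label{flat}
Each $u_{\chi\chi'}$ lies in $\Pic^0(J_{\bar F})$.
\end{Lem}

\begin{proof}
We may compute its first Chern class on the fiber over a general complex point $b$. There the algebra $\cO(\psi^{-1}(b))$ is spanned by idempotents $e_\chi$, and $u_{\chi\chi'}$ restricts to the line bundle $e_{\chi'}\cA e_\chi$ on $M_b$. The vector fields in Theorem~\ref{azumaya}(3) form a frame on $M_b$, and their lifts kill the idempotents. They therefore define a flat connection on this line bundle.

Thus $c_1(u_{\chi\chi'})$ vanishes in $H^2(M_b,\C)$. The complement of $M_b$ is a union of translates of the theta divisor, so $c_1(u_{\chi\chi'})=m_{\chi\chi'}[\Theta_0]$ with $m_{\chi\chi'}\in\Q$. These numbers are Galois invariant, and $m_{\chi\chi'}+m_{\chi'\chi''}=m_{\chi\chi''}$. Hence $w\mapsto m_{w\chi,\chi}$ is a homomorphism from the Galois group to $\Q$ with finite image, and so it is zero. The Galois group acts transitively on the embeddings, which proves the lemma.
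\end{proof}

\subsection{The spectral curve of the universal $q$-oper}

Let $\cL$ be the spectral sheaf of the universal $q$-oper. Its restriction to $\widetilde C_{F'}$ is a line bundle. The dual of its fiber at $(P,z,\lambda)$, for $z,\lambda\in\C^*$, is the space of sequences $(v_j)_{j\in\Z}$ such that $v_{j+\ell}=\lambda v_j$ and
\begin{equation}\label{rec}
v_{j+N}-T_1(q^jz)v_{j+N-1}+\dots+(-1)^N\Lambda(q^jz)v_j=0.
\end{equation}
These are $\ell$ equations, indexed by $j$ modulo $\ell$. The coordinate $v_j$ corresponds to the section $\nabla^j$ of $\cL$.

When $n>\ell$, each $T_k$ with $k<N$ has at least $\ell$ consecutive free coefficients. The values $T_k(q^jz)$, together with $z$ and the unused coefficients, are then coordinates on $\Op\times\C^*$. This is how the hypothesis $n>\ell$ enters.

\begin{Lem}\label{pic}
Suppose that $n>\ell$.
\begin{enumerate}
\item If a class in $\Br(\cC)$ vanishes on $C_{F'}$, then it vanishes on $\widetilde C$.
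\item The group $\Pic(\widetilde C_{F'})$ is generated by $\cL$ and the points above the boundary. These points are defined over $F$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $Y\subset\Op\times(\C^*)^2\times\PP^{\ell-1}$ be the scheme of solutions $(P,z,\lambda,[v])$ of \eqref{rec}. Its generic fiber over $\Op$ is $\widetilde C_{F'}$ with the boundary removed. Every component of $Y$ has dimension at least $g+1$.

On the open set $Y^\circ$ where all $v_j\ne0$, we solve the equations for the $T_1(q^jz)$. So $Y^\circ$ is the product of the $(z,\lambda)$-torus, another torus, and an affine space.

We claim that the stratum where exactly $r$ of $v_0,\dots,v_{\ell-1}$ vanish has dimension at most $g+1-r$. The $j$th equation can be solved for one of the $T_k(q^jz)$ unless $v_{j+1}=\dots=v_{j+N-1}=0$. In that case $v_j$ and $v_{j+N}$ are nonzero, because $N$ consecutive zeros force $v=0$. The equation then prescribes the ratio of two consecutive nonzero terms of $v$ as a function of $z$. Such conditions are independent. If they link all the nonzero terms around $\Z/\ell$, the last one prescribes $\lambda$. Each equation therefore lowers the dimension by one, which proves the claim.

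In particular, $Y^\circ$ is dense in $Y$. Next consider the open set where $v_i\ne0$ for all $i\not\equiv j$ modulo $\ell$. If $N\ge3$, every equation can be solved for some $T_k(q^iz)$ using a coefficient that does not vanish there. If $N=2$, solve equation $j-1$ for $v_{j+1}$ and the others for $T_1$; here we use $\ell\ge3$. In both cases this open set lies in an affine space as an open subset, with $v_j$ as a coordinate. Together with the claim, this shows that $v_j=0$ cuts out at most one point on the generic fiber, and that this point is reduced.

The open part of $\widetilde C_{F'}$ defined by $Y^\circ$ has trivial Picard group, since its coordinate ring is a localization of a factorial ring. Its complement consists of boundary points and the points $v_j=0$. Each of the latter represents $\cL$ modulo the boundary, which proves (2).

For (1), the pullback of the class to $\pi^{-1}\cC^\circ\cong(\C^*)^2\times\mathbb A^{g-1}$ comes from the $(z,\lambda)$-torus by homotopy invariance. It dies in $\C(Y^\circ)$, which is purely transcendental over $\C(z,\lambda)$. It is therefore zero in the function field of $\widetilde C$, and hence on the smooth curve $\widetilde C$.
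\end{proof}

\begin{Lem}\label{cone}
Suppose that $n>\ell$. There is a point of $\cC^\circ\times_B\Op$ with an \'etale neighborhood that maps smoothly to the cone of singular $2\times2$ matrices. The point maps to the vertex, and $\cL$ is the pullback of the cokernel of the tautological matrix.
\end{Lem}

\begin{proof}
It suffices to find $(P,z,\lambda)$ at which $m(P)$ has corank two and its derivative maps the tangent space of $\Op\times(\C^*)^2$ onto $\mathrm{Hom}(\ker,\mathrm{coker})$. The Schur complement of an invertible block then gives the required smooth map.

Fix $z$ with $\av\Lambda(x)\ne0$. We may prescribe the middle coefficients of the recursion \eqref{rec} freely. We take it to be a product $P'P''$ of recursions with $\ell$-periodic coefficients, where
\[
(P''v)_j=v_{j+2}-t_jv_{j+1}+a_jv_j,\qquad \lambda^2=\prod_{j=0}^{\ell-1}a_j.
\]
If $N=2$, let $P'=1$ and $a_j=\Lambda(q^jz)$. If $N\geq3$, let the $a_j$ equal a large constant, and let $(P'v)_j=v_{j+N-2}+a_j'v_j$ with $a_j'a_j=(-1)^N\Lambda(q^jz)$. In either case $P'$ is invertible on sequences with multiplier $\lambda$. It is thus enough to treat $P''$, varying only the $t_j$ and $\lambda$.

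We choose vectors $w_j\in\C^2$ such that
\[
w_{j+\ell}=\lambda w_j,\qquad \det(w_{j+1},w_{j+2})=a_j\det(w_j,w_{j+1})\neq0.
\]
To do this, pick $w_0,\dots,w_{\ell-2}$ with the required determinants and with $w_{\ell-2}$ not proportional to $w_0$. The two remaining conditions determine $w_{\ell-1}$. There are then unique $t_j$ with $P''w=0$. For these $t_j$, the monodromy $\Psi\in\GL(2)$ of the recursion is the scalar $\lambda$.

In a neighborhood of this point, the matrix of $P''$ is equivalent to the direct sum of $\Psi-\lambda$ and an identity matrix. Varying $t_j$ changes $\Psi$ by a nonzero nilpotent matrix whose kernel is the line of solutions vanishing at $j+1$. The vectors $w_{\ell-2},w_{\ell-1},w_\ell$ are pairwise independent, so we obtain three nilpotent matrices with distinct kernels. They span $\mathfrak{sl}_2$, and varying $\lambda$ gives the scalars.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

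Let $\cK_\sigma$ be the pullback of $\cK$ to $\Op\times_B\Higgs$. This variety is Cohen--Macaulay, and its smooth open subset $\Op\times_BJ$ has complement of codimension at least two. It is therefore normal. For $k\in\Z$, we write $\cK_\sigma^{[k]}$ for the $k$th reflexive power. By the properties recalled in Section~\ref{s:fm}, the powers $k=\pm1$ are the pullbacks of $\cK$ and $\cK^\vee$.

\smallskip
\emph{Step 1: comparison of conjugates.} By Proposition~\ref{torsor}, there are $\xi_{\chi\chi'}\in\Pic^0(C_{\bar F})$ with $\pi^*\xi_{\chi\chi'}=\cL_\chi\otimes\cL_{\chi'}^{-1}$. We claim that for some integer $k$ and all $\chi,\chi'$,
\begin{equation}\label{key}
u_{\chi\chi'}=\cP_{\xi_{\chi\chi'}}^{\otimes k}.
\end{equation}

Let $\iota:\cC\to\Higgs$ be the Abel--Jacobi map $p\mapsto\mathcal I_p^\vee(-O_1)$, which is defined on all of $\cC$. By Lemmas~\ref{extend} and \ref{pic}(1), the gerbe $\pi^*\iota^*\alpha$ can be trivialized on $\widetilde C$, over the field $F$. Then $\pi^*\iota^*\overline\cV$ becomes a line bundle on $\widetilde C_{F'}$. By Lemma~\ref{pic}(2), it is the product of some $\cL^{\otimes k}$ and a line bundle defined over $F$. Hence
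\[
\pi^*\iota^*u_{\chi\chi'}=\pi^*\xi_{\chi\chi'}^{\otimes k}.
\]
The map $\pi^*$ is injective on $\Pic^0$, because $\pi_*\cO$ is the sum of $\cO$ and line bundles of negative degree. The map $\iota^*:\Pic^0(J_{\bar F})\to\Pic^0(C_{\bar F})$ is an isomorphism taking $\cP_\xi$ to $\xi$. Lemma~\ref{flat} now gives \eqref{key}.

\smallskip
\emph{Step 2: comparison of gerbes.} By \eqref{equiv} and \eqref{key}, the $(\alpha-k\gamma)$-twisted line bundle $\overline\cV\otimes\cK_\sigma^{[-k]}$ on $J_{F'}$ is isomorphic to all its conjugates. The class $\alpha-k\gamma$ is trivial on the zero section, since $\Br(B)=0$. We may therefore rigidify the bundle along that section. The isomorphisms between conjugates are then unique and form a descent datum.

The bundle thus descends to $J_F$, and so $\alpha=k\gamma$ in $\Br(J_F)$. Since $\Higgs$ is smooth, the equality holds in $\Br(\Higgs)$. Choose an equivalence between the two gerbes. After modifying it by a line bundle on $\Higgs$, we have $\cV\cong\cK_\sigma^{[k]}$ on $M_{F'}$.

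Both sheaves are reflexive of rank one on the normal variety $X$. The fibers of $X\to\Op$ are integral and $\Op$ is an affine space, so each prime divisor of $X$ that misses the generic fiber is principal. We conclude that
\begin{equation}\label{VK}
\cV\cong\cK_\sigma^{[k]}\quad\text{on }X.
\end{equation}

\smallskip
\emph{Step 3: $k=\pm1$.} Let $(p,P)$ be the point of Lemma~\ref{cone}. Replace $B$ by an \'etale neighborhood of $\psi(P)$ over which some $\tau$ as in Proposition~\ref{torsor} exists, and write $\cL=\pi^*\cS\otimes\tau$. By Lemma~\ref{theta}(2), we may also assume that $J$ has a section $\eta$ such that $\iota'=\eta\otimes\iota$ sends $p$ into $M$.

Consider the sheaf $\iota'^*\cV$ on $\cC\times_B\Op$, above the open set $\iota'^{-1}(M)$. Its direct image to the smooth variety $\cC$ is the pullback of a locally free sheaf on $M$. It is therefore maximal Cohen--Macaulay.

Over $\cC^{\mathrm{sm}}$, formulas \eqref{poinc} and \eqref{VK} identify this sheaf with $\cS^{\otimes k}$, up to a line bundle pulled back from $\Op$. The complement of this locus has codimension at least two. Hence the reflexive power $\cS^{[k]}$ is Cohen--Macaulay at $(p,P)$.

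By Lemma~\ref{cone}, the $k$th reflexive power of the tautological cokernel on the cone of singular $2\times2$ matrices is then Cohen--Macaulay. Up to interchanging the factors, this module is
\[
\bigoplus_{r\in\Z}H^0\big(\PP^1\times\PP^1,\cO(r+k,r)\big).
\]
If $|k|\ge2$, then $H^1(\cO(r+k,r))\ne0$ for some $r$, and the module has depth two on a threefold. So $|k|\le1$. Finally, $k\ne0$ because $\alpha\neq0$ by Theorem~\ref{azumaya}(4).

\smallskip
\emph{Step 4: conclusion.} We have $\alpha=\pm\gamma$. Let $\Phi$ be the equivalence $\Phi_\pm$ of \eqref{FM} with the sign of $k$. Then $\Phi(\sigma_*\cO_{\Op})$ is the direct image of $\cK_\sigma^{[k]}$ to $\Higgs$. By \eqref{VK}, its restriction to $M$ is $\cA$, with the right action of $\cO(\Op)$. The kernel is flat over $\Op$, so taking the fiber at $P$ gives the formula for $\Phi(\cO_{\sigma(P)})$. This proves (1).

Take $a=a_\pm$, again with the sign of $k$. By \eqref{poinc}, we have $a^*\cP_{\xi_{ij}}^{\otimes k}\cong\xi_{ij}\boxtimes\cP_{\xi_{ij}}^{\otimes k}$, which gives the equivalence $a^*\alpha\cong\cG\boxtimes\alpha$. Suppose that $E$ corresponds over $U_i$ to the sheaf $\cS_i$, rigidified at $O_1$. Then $\Phi(\cO_E)$ is represented by $\cP(\cS_i,\,\cdot\,)$ or its dual. Applying \eqref{equiv} in the second variable, together with \eqref{poinc}, we obtain
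\[
a^*\Phi(\cO_E)\cong\cS_i\boxtimes\Phi(\cO_E).
\]
These isomorphisms are compatible with the transition bundles $\xi_{ij}$, and this proves (2). \qed

\end{document}
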